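# Gravity–capillary waves driven by a piston: well-posedness and exact controllability

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a laboratory tank, waves are produced and absorbed by moving a wall. We ask which waves can be obtained in this way. The fluid obeys the full two-dimensional water-wave equations with surface tension, and the only control is the position of the wall. We prove that every small, sufficiently regular state can be driven exactly to any other one, in any positive time. To our knowledge, exact controllability of the nonlinear equations was known only with a pressure field chosen freely on an open set. In the proof, as for bilinear quantum systems on graphs, a moment problem is solved at the price of a polynomial loss. We show that a quasilinear equation can tolerate this loss. As a second application, one plate separating two basins controls both of them when the ratio of their lengths is an algebraic irrational number.

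## 1. Introduction

The piston is among the simplest and most common wave makers. It is a vertical wall that slides along the tank, so the experimenter chooses a single function of time, while the free surface has infinitely many degrees of freedom.

We consider an incompressible, irrotational fluid filling $\{0<x_1<\pi\ell(t),\ 0<x_2<h(t,x_1)\}$. With gravity $g>0$ and surface tension $\kappa>0$, the height $h$ and the velocity potential $\Phi$ satisfy

$$
\begin{cases}
\Delta\Phi=0 & \text{in the fluid},\\
\partial_n\Phi=0 & \text{on the bottom and on } x_1=0,\\
\partial_1\Phi=\pi\ell'(t) & \text{on } x_1=\pi\ell(t),\\
\partial_th=\partial_2\Phi-\partial_1h\,\partial_1\Phi & \text{on } x_2=h,\\
\partial_t\Phi+\frac12|\nabla\Phi|^2+gh=\kappa\,\partial_1\Big(\dfrac{\partial_1h}{\sqrt{1+(\partial_1h)^2}}\Big) & \text{on } x_2=h,\\
\partial_1h=0 & \text{at both walls}.
\end{cases}\tag{WW}
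$$

The control is $\ell$. The question is whether, given two states of the fluid, some motion of the piston turns the first exactly into the second.

For the linearized equations, control by wave makers goes back to Reid and Russell [19] and Reid [18]; see also [14, 22]. Coron [8] proved nonlinear controllability with a scalar input for the shallow-water model of a moving tank. For the full equations, Alazard, Baldi and Han-Kwan [2] proved local exact controllability by a surface pressure $P(t,x)$ supported in an open set, and Zhu [23] extended this to three dimensions. In both works the control is an arbitrary function of space at each time. Recent results with finitely many scalar controls [7, 15] concern semilinear Schrödinger equations.

We know of no exact controllability result for the full water-wave equations with a wave maker, or with any finite number of scalar controls. There are three obstacles.

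- A fixed tank reduces to a periodic problem by reflection. With a moving wall, the reflection leaves a forcing term that is only Lipschitz, and this limits the spatial regularity of the solution.
- The equations are quasilinear, so the inverse mapping theorem does not apply. The scheme of [2], like the Nash–Moser approach of [5], must control linear systems attached to nearby trajectories. With a scalar input, these no longer reduce to exponential moment problems. See [16] for the same difficulty in quantum control.
- When one wall acts on two basins, the frequencies have no uniform gap.

For the third obstacle, we follow the work of Duca [9] on quantum graphs, which builds on the divided differences of Avdonin and Moran [4]. There, the uniform gap is replaced by three conditions. The frequencies form clusters of bounded size, Diophantine approximation separates them polynomially inside each cluster, and the coupling coefficients decay at most polynomially. The moment problem is then solvable with a finite loss of derivatives. In [9], this loss is absorbed by a regularizing property of the equation.

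We show that a quantitative form of these conditions suffices for quasilinear equations, whatever the size of the loss. We apply infinitely many corrections on consecutive time intervals, each computed from the linearization at rest alone. The iteration converges because a control that is smooth in time produces a solution that is smooth in time, even if it is rough in space.

Corrections on consecutive intervals come from parabolic control [1, 13], where dissipation removes the high frequencies. Here time regularity plays that role, with frequency cutoffs chosen as in the Nash–Moser method. Regular, compactly supported controls are used in [6] to gain regularity at the final time. Our Cauchy theory follows Kato's method of time derivatives [11], with the good unknown as used by Lannes [12].

### The tank with a piston

Let $H^s_e$ be the space of real, even, $2\pi$-periodic $H^s$ functions with zero mean. Let $\pi m$ be the volume of the fluid, which is conserved. When the piston is at rest, we describe the state by $(\ell,\eta,\psi)$, where

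$$h(\ell x)=\frac{m+\eta(x)}{\ell},\qquad \psi(x)=\Phi\big(\ell x,h(\ell x)\big)+\text{const},\qquad 0\le x\le\pi .$$

These unknowns are extended to a moving piston in Lemma 2.2.

**Theorem 1.1.** *Let $g,\kappa,m,\ell_*>0$ and let $k\ge4$ be an integer. There is $s>0$ such that, for every $T>0$, there is $\varepsilon>0$ with the following property. Suppose that*

$$|\ell_j-\ell_*|+\|\eta_j\|_{H^s_e}+\|\psi_j\|_{H^s_e}\le\varepsilon,\qquad j=0,1 .$$

*Then there are $\ell\in C^k([0,T])$, equal to $\ell_0$ near $0$ and to $\ell_1$ near $T$, and a classical solution of* (WW) *with*

$$(\eta,\psi)\in C^0\big([0,T];H^3_e\times H^3_e\big)\cap C^1\big([0,T];H^{5/2}_e\times H^2_e\big),$$

*such that $(\eta,\psi)(0)=(\eta_0,\psi_0)$ and $(\eta,\psi)(T)=(\eta_1,\psi_1)$.*

**Corollary 1.2.** *For any $\ell_0,\ell_1>0$, the piston can be moved from $\ell_0$ to $\ell_1$ in finite time so that a fluid initially at rest is exactly at rest at the end.*

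**Remark 1.3.** The exponent $s$ is large and we do not optimize it. Surface tension is essential to the proof, since for $\kappa=0$ the frequencies have infinite density. We make no claim about three-dimensional waves or other contact angles.

### Scheme of the work

Section 2 reduces (WW) to a periodic system and describes its spectrum. Section 3 states an abstract theorem and deduces from it Theorem 1.1 and the result on two basins. Section 4 treats well-posedness, and Section 5 proves the abstract theorem. The Dirichlet–Neumann operator and the moment problem are studied in Appendices A and B.

## 2. Preliminaries

### 2.1. Mathematical framework and notations

Let $S>0$ and $\psi$ be $2\pi$-periodic. Let $\varphi$ be the periodic harmonic function in $\{0<y<S(x)\}$ with $\varphi_y=0$ on $y=0$ and $\varphi=\psi$ on $y=S$. We set

$$(V,B)=\nabla\varphi|_{y=S},\qquad G(S)\psi=B-S_xV,\qquad \mathcal N=\tfrac12(V^2+B^2)-B\,G(S)\psi .$$

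Equivalently,

$$B=\frac{G(S)\psi+S_x\psi_x}{1+S_x^2},\qquad V=\psi_x-BS_x,\qquad \mathcal N=\frac{\psi_x^2}2-\frac{(G(S)\psi+S_x\psi_x)^2}{2(1+S_x^2)}. \tag{2.1}$$

The operator $G(S)$ is symmetric and annihilates constants. The following facts are classical (see [12]). We prove them in Appendix A at the regularity we need.

**Lemma 2.1.** *Let $S_0>0$ be a constant.*

1. *For $r\ge2$ and $\frac12\le\sigma\le r$, the map $S\mapsto G(S)$ is analytic from a neighborhood of $S_0$ in $H^r$ into $\mathcal L(H^\sigma,H^{\sigma-1})$.*
2. *For $S$ near $S_0$ in $H^3$, $\psi\in H^3$ and $\dot S\in H^2$, we have $dG(S)[\dot S]\psi=-G(S)(B\dot S)-(V\dot S)_x$.*
3. *For such $S$ and all $f,w\in H^2$, we have $\big|\int fw_x\,G(S)w\big|\le C\|f\|_{H^2}\|w\|_{H^{1/2}}^2$.*

We now subtract a straining flow and reflect across the walls, as is done for fixed canals in [3]. Let $q\in H^1$ be the periodic extension of $x^2$ from $[-\pi,\pi]$:

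$$q=\frac{\pi^2}3+4\sum_{n\ge1}\frac{(-1)^n}{n^2}\cos nx .$$

**Lemma 2.2.** *Put $S=(m+\eta)/\ell^2$ and*

$$h=\ell\,S(t,x_1/\ell),\qquad \Phi=\frac{\ell'}{2\ell}(x_1^2-x_2^2)+\varphi(t,x_1/\ell,x_2/\ell).$$

*For even $\eta,\psi$, and up to adding a function of time to $\Phi$, system* (WW) *is equivalent to*

$$
\begin{cases}
\eta_t=G(S)\psi,\\[2pt]
\psi_t=-\ell^{-2}\mathcal N-g\ell S+\dfrac\kappa\ell\Big(\dfrac{S_x}{\sqrt{1+S_x^2}}\Big)_x-\big(\ell'^2-\tfrac12\ell\ell''\big)S^2-\tfrac12\ell\ell''q,
\end{cases}\tag{2.2}
$$

*where the mean is subtracted from the last right-hand side.*

*Proof.* The function $\Phi$ is harmonic. The conditions on the bottom and on the walls hold because $\varphi_y=0$ at $y=0$, and $\varphi_x=S_x=0$ at $x=0,\pi$.

Let $\omega=\ell'/\ell$. On the surface,

$$h_t=\ell S_t+\ell'S-\ell'xS_x,\qquad \partial_2\Phi-\partial_1h\,\partial_1\Phi=-\ell'S-\ell'xS_x+\ell^{-1}G(S)\psi .$$

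The kinematic condition is therefore $(\ell^2S)_t=G(S)\psi$. Next,

$$\partial_t\Phi+\tfrac12|\nabla\Phi|^2=\varphi_t-2\omega y\varphi_y+\frac{|\nabla\varphi|^2}{2\ell^2}+\frac{\omega^2+\omega'}2x_1^2+\frac{\omega^2-\omega'}2x_2^2 .$$

Since $\psi_t=\varphi_t+BS_t$ and $S_t=-2\omega S+\ell^{-2}G(S)\psi$, the first three terms equal $\psi_t+\ell^{-2}\mathcal N$ on the surface. The last two equal $\frac12\ell\ell''x^2+(\ell'^2-\frac12\ell\ell'')S^2$. ∎

We work in the spaces

$$X_1=H^3_e\times H^3_e\ \subset\ X=H^{5/2}_e\times H^2_e\ \subset\ Y_1=H^2_e\times H^1_e\ \subset\ Y=H^1_e\times H^{1/2}_e. \tag{2.3}$$

We write $C^jX$ for $C^j(I;X)$, where $I$ is an interval of length between $1$ and $2$. The interpolation inequality $\|f\|_{C^j}\le C\|f\|_{C^0}^{1-j/N}\|f\|_{C^N}^{j/N}$ holds for Banach-valued functions. For $0\le j\le N$ and $\Lambda\ge1$, it gives

$$\Lambda^{-j}\|f\|_{C^j}\le C\big(\|f\|_{C^0}+\Lambda^{-N}\|f\|_{C^N}\big), \tag{2.4}$$

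$$\|f\|_{C^j}\|\tilde f\|_{C^{N-j}}\le C\big(\|f\|_{C^0}\|\tilde f\|_{C^N}+\|f\|_{C^N}\|\tilde f\|_{C^0}\big),\qquad \|\Psi(f)-\Psi(0)\|_{C^N}\le C\|f\|_{C^N}. \tag{2.5}$$

In the last inequality, $\Psi$ is analytic near $0$ and only $\|f\|_{C^0}$ has to be small.

### 2.2. Spectral properties

Write $\ell=\ell_*+v$ and $U=(\eta,\psi)$, and let $h_0=m/\ell_*$ be the depth at rest. The linearization of (2.2) is $U'=A_0U+v''\mathbf b$, with

$$A_0U=(G_0\psi,-K_0\eta),\qquad \mathbf b=\Big(0,-\frac{\ell_*}2\Big(q-\frac{\pi^2}3\Big)\Big).$$

The operators $G_0$ and $K_0$ multiply $\cos nx$ by $G_n=n\tanh(h_0n/\ell_*)$ and $K_n=g\ell_*^{-1}+\kappa n^2\ell_*^{-3}$, respectively.

For the norm $\|U\|_Y^2=\int(\eta K_0\eta+\psi G_0\psi)$, the operator $A_0$ is skew-adjoint with domain $X$. An orthonormal basis of the complexified space is given by

$$e_{\pm n}=\frac1{\sqrt{2\pi}}\big(K_n^{-1/2},\pm iG_n^{-1/2}\big)\cos nx,\qquad A_0e_{\pm n}=\pm i\,\Omega(n/\ell_*)\,e_{\pm n},$$

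where $\Omega(\xi)=\sqrt{(g+\kappa\xi^2)\,\xi\tanh(h_0\xi)}$. The Fourier series of $q$ gives

$$|\langle e_{\pm n},\mathbf b\rangle_Y|\ge c\,n^{-3/2}. \tag{2.6}$$

**Lemma 2.3.** *Let $L,L'>0$.*

1. *We have $\Omega(n\pi/L)\asymp n^{3/2}$. These numbers are uniformly separated, and an interval of length $R\ge1$ contains at most $CR^{2/3}$ of them.*
2. *If $L'/L$ is an algebraic irrational number, then $|\Omega(n\pi/L)-\Omega(n'\pi/L')|\ge c\,n^{-2}$ for all $n,n'\ge1$.*

*Proof.* On every half-line $[\xi_0,\infty)$ with $\xi_0>0$, we have $\Omega\asymp\xi^{3/2}$ and $\Omega'\ge c\sqrt\xi$. Hence $\Omega((n+j)\pi/L)-\Omega(n\pi/L)\ge cj^{3/2}$, which gives the first point.

Roth's theorem [20] implies $|z-n'/n|\ge c_zn^{-3}$ for every algebraic irrational $z$. Thus $|n/L-n'/L'|\ge cn^{-2}$, and the second point follows from the lower bound on $\Omega'$. ∎

## 3. Main results

### 3.1. Abstract controllability result

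Let $X_1\subset X\subset Y_1\subset Y$ be real Hilbert spaces with dense, continuous embeddings. We consider

$$U'=F(U,p),\qquad p=(v,v',v''), \tag{3.1}$$

with a real control $v$. We write $\mathbf U=(U,p)$ and $A(\mathbf U)=D_UF(\mathbf U)$. Norms of $\mathbf U$ include the corresponding norms of $p$. We assume that

$$F(0)=0,\qquad DF(0)\mathbf U=A_0U+v^{(r)}\mathbf b,$$

for some $\mathbf b\in Y$ and $r\in\{0,1,2\}$.

**Assumptions I.** The operator $A_0$ is skew-adjoint in $Y$ with domain $X$. The complexification of $Y$ has an orthonormal basis $(e_j)_{j\in\mathbb Z^*}$ with $A_0e_j=i\nu_je_j$, $\nu_j\ne0$ and $e_{-j}=\bar e_j$. There are $\alpha\in(0,1)$, $d\in\mathbb N$ and $c,C>0$ such that:

1. every interval of length $R\ge1$ contains at most $CR^\alpha$ of the $\nu_j$;
2. $|\nu_j-\nu_l|\ge c(1+|\nu_j|)^{-d}$ for $l\ne j$;
3. $|\langle e_j,\mathbf b\rangle_Y|\ge c(1+|\nu_j|)^{-d}$.

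These are the spectral conditions of [9], with the bound on clusters made quantitative at all scales.

**Assumptions II.**

1. Near $0$, the map $F$ is analytic from $X\times\mathbb R^3$ to $Y$ and from $X_1\times\mathbb R^3$ to $Y_1$. The operator $A_0$ is an isomorphism $X\to Y$ and $X_1\to Y_1$.
2. There are bounded symmetric bilinear forms $E_{\mathbf U}$ on $Y$, depending analytically on $\mathbf U$ near $0$ in $X\times\mathbb R^3$, such that $E_0$ is coercive and
$$|E_{\mathbf U}(Z,A(\mathbf U)Z)|\le C\|Z\|_Y^2$$
for all $Z\in X$ and all $\mathbf U$ near $0$ in $X_1\times\mathbb R^3$.

We use the norm $\|Z\|_X=\|A_0Z\|_Y$. Solutions of (3.1) are understood in $C^0X_1\cap C^1X$.

**Definition 3.1.** Given a small $U_0\in X_1$ and a small $a\in\mathbb R$, define recursively

$$U_{j+1}=\partial_t^j\Big|_{t=0}F\Big(\sum_{l\le j}\frac{t^l}{l!}U_l,\ (a,0,0)\Big).$$

These are the time derivatives at $0$ prescribed by (3.1) when $v\equiv a$. We set $[U_0,a]_N=|a|+\sum_{j\le N}\|U_j\|_{X_1}$ if $U_0,\dots,U_N\in X_1$, and $[U_0,a]_N=\infty$ otherwise.

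**Theorem 3.2.** *Let Assumptions I and II hold, and let $k\ge4$. There is $N$ such that, for every $T>0$, there is $\varepsilon>0$ with the following property. If $[U_0,a]_N\le\varepsilon$, there are $v\in C^k([0,T])$, equal to $a$ near $0$, and a solution of* (3.1) *with $U(0)=U_0$, such that $U$ and $v$ vanish near $T$.*

*Proof.* See Section 5. ∎

### 3.2. Proof of Theorem 1.1

Let $F$ be the right-hand side of (2.2) with $\ell=\ell_*+v$, on the spaces (2.3).

**1) Validation of Assumptions I.** They hold with $\alpha=2/3$, by (2.6) and the first point of Lemma 2.3.

**2) Validation of Assumptions II.1.** The isomorphism properties follow from $G_n\asymp n$ and $K_n\asymp n^2$.

On $X\times\mathbb R^3$, Lemma 2.1 and (2.1) show that $G(S)\psi$, $B$, $V$ and $\mathcal N$ are analytic with values in the algebra $H^1$. The curvature is analytic with values in $H^{1/2}$, since $H^{3/2}$ is an algebra. On $X_1\times\mathbb R^3$, the first four quantities take values in $H^2$ and the curvature in $H^1$. Finally, $q\in H^1$.

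**3) Validation of Assumptions II.2.** For $Z=(\zeta,\phi)$, put $w=\phi-\ell^{-2}B\zeta$. With $\gamma=(1+S_x^2)^{-3/2}$ and $G=G(S)$, define

$$E_{\mathbf U}(Z,Z)=\kappa\ell^{-3}\int\gamma\,\zeta_x^2+\int w\,Gw .$$

This form is analytic in $\mathbf U\in X\times\mathbb R^3$, because $\gamma\in L^\infty$, $B\in H^1$ and $G\in\mathcal L(H^{1/2},H^{-1/2})$ are. It is coercive at $\mathbf U=0$ by Poincaré's inequality.

Now let $\mathbf U$ be small in $X_1\times\mathbb R^3$, so that $B,V,\gamma$ are bounded in $H^2$. Let $Z\in X$, $(\zeta^\sharp,\phi^\sharp)=A(\mathbf U)Z$ and $w^\sharp=\phi^\sharp-\ell^{-2}B\zeta^\sharp$. The variation of $S$ is $\ell^{-2}\zeta$, so Lemma 2.1 gives

$$\zeta^\sharp=Gw-\ell^{-2}(V\zeta)_x .$$

By (2.1), the variation of $\mathcal N$ is

$$V\phi_x-\ell^{-2}BV\zeta_x-B\zeta^\sharp=Vw_x+\ell^{-2}VB_x\zeta-B\zeta^\sharp .$$

Therefore, up to an additive constant,

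$$w^\sharp=\kappa\ell^{-3}(\gamma\zeta_x)_x-\ell^{-2}Vw_x-c_0\zeta,\qquad c_0=\frac g\ell+\frac{2\ell'^2-\ell\ell''}{\ell^2}S+\frac{VB_x}{\ell^4},$$

and $c_0$ is bounded in $H^1$. The terms $\int\gamma\zeta_x(Gw)_x$ and $\int(\gamma\zeta_x)_xGw$ cancel, which leaves

$$E_{\mathbf U}(Z,A(\mathbf U)Z)=-\kappa\ell^{-5}\int\gamma\zeta_x(V\zeta)_{xx}-\ell^{-2}\int Vw_xGw-\int c_0\zeta\,Gw .$$

The first integral equals

$$\int\gamma V_{xx}\zeta\zeta_x+\int\big(2\gamma V_x-\tfrac12(\gamma V)_x\big)\zeta_x^2=O(\|\zeta\|_{H^1}^2).$$

The second is $O(\|w\|_{H^{1/2}}^2)$ by the third point of Lemma 2.1. The third is $O(\|\zeta\|_{H^1}\|w\|_{H^{1/2}})$. All three are thus $O(\|Z\|_Y^2)$.

**4) Conclusion.** When $p=(a,0,0)$, the term containing $q$ is absent. By Lemma 2.1, $F$ is then analytic near $0$ from $(H^\sigma_e)^2$ to $(H^{\sigma-2}_e)^2$ for every $\sigma\ge3$, jointly with $a$. It also vanishes at $U=0$. By induction, $\|U_j\|_{H^{s-2j}}\le C\|U_0\|_{H^s}$ for $j\le N$ and small data, where $s=2N+3$. Hence

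$$[U_0,a]_N\le C\big(|a|+\|U_0\|_{H^s}\big).$$

Theorem 3.2 drives both $(\ell_0,\eta_0,\psi_0)$ and $(\ell_1,\eta_1,-\psi_1)$ to $(\ell_*,0,0)$ in time $T/2$. System (2.2) is invariant under $(\ell,\eta,\psi)(t)\mapsto(\ell,\eta,-\psi)(T-t)$. We reverse the second trajectory and append it to the first. ∎

*Proof of Corollary 1.2.* Call two lengths equivalent if their rest states can be joined by a motion of the piston that is constant near its endpoints. Concatenation and time reversal make this an equivalence relation. By Theorem 1.1 its classes are open, so $(0,\infty)$ is a single class. ∎

### 3.3. Controllability of two basins separated by a plate

Consider a tank of length $L_1+L_2$, divided by a watertight vertical plate at $x_1=L_1+v(t)$. Both basins have depth $h_0$ at rest when $v=0$. After reflecting the right basin, we obtain two copies of (2.2), with $\pi\ell=L_1+v$ and $\pi\ell=L_2-v$.

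**Theorem 3.3.** *If $L_1/L_2$ is an algebraic irrational number, the conclusion of Theorem 1.1 holds for both basins simultaneously. For some $s$ and every $T>0$, one motion of the plate joins any two sufficiently small states $(v,U^{\rm left},U^{\rm right})\in\mathbb R\times(H^s_e)^4$ in time $T$.*

*Proof.* Assumptions II pass to the product system, with the sum of the two energies. The frequencies are $\pm\Omega(n\pi/L_1)$ and $\pm\Omega(n\pi/L_2)$. Assumptions I follow from (2.6) and Lemma 2.3, applied to the two lengths in both orders. We conclude as in step 4 above. ∎

If $L_1/L_2$ is rational, there are double eigenvalues and the linearized system is not controllable.

**Remark 3.4.** The proof also applies to a fixed tank driven by a pressure $v(t)P(x)$, with $r=0$ and $a=0$. It suffices that $P\in H^1$ be even, with cosine coefficients bounded below in modulus by a power of $1/n$. An example is $P=(x_0-|x|)_+$ with $x_0/\pi\in(0,1)$ algebraic and irrational, whose coefficients are proportional to $n^{-2}\sin^2(nx_0/2)$. Thus, in a tank, one fixed pressure profile with arbitrarily small support can replace the distributed control of [2].

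## 4. Well-posedness and regularity in time

Throughout this section, $I=[0,2]$ and Assumptions II hold, with $A_0$ skew-adjoint.

**Proposition 4.1.** *Let $J\ge2$. There are $\delta_1,C>0$ with the following property. Let $v\in C^\infty(I)$ equal $a$ near $0$, and suppose that*

$$\delta:=[U_0,a]_{J+2}+\|v\|_{C^4}\le\delta_1 .$$

*Then* (3.1) *has a solution $U\in C^JX$ with $U(0)=U_0$, whose restriction to $[0,t]$ depends only on $U_0$ and $v|_{[0,t]}$. It satisfies*

$$\|U\|_{C^JX}\le C\big([U_0,a]_{J+2}+\|v\|_{C^{J+4}}\big), \tag{4.1}$$

$$\|U(t)\|_X\le C\big(\|U(t')\|_X+\|v\|_{C^3([t',t])}\big),\qquad t'\le t. \tag{4.2}$$

Note that $\|v\|_{C^{J+4}}$ is not required to be small.

We use Kato's theorem in the following form [17, Chapter 5, Theorems 2.3, 4.8 and 5.3]. A family $A(t)$ of generators on $Y$ is *stable* if, for some $M,\lambda_0$ and all $\lambda>\lambda_0$, the time-ordered products of $n$ resolvents $(\lambda-A(t_j))^{-1}$ have norm at most $M(\lambda-\lambda_0)^{-n}$. Stability persists under uniformly bounded perturbations. A stable family with constant domain $X$ and $A\in C^1\mathcal L(X,Y)$ has a propagator bounded by $Me^{\lambda_0(t-t')}$. For $Z(0)\in X$ and $f\in C^1Y$, Duhamel's formula gives the unique solution in $C^0X\cap C^1Y$ of

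$$Z'=A(t)Z+f. \tag{4.3}$$

**Lemma 4.2.** *Let $N\ge1$, $\mathbf U\in C^NX\cap C^0X_1$ and $f\in C^NY$. Suppose that $\|\mathbf U\|_{C^0X_1}+\|\mathbf U\|_{C^1X}$ is small, and put $A(t)=A(\mathbf U(t))$. Suppose also that $Z(0),\dots,Z^{(N-1)}(0)$, computed from* (4.3)*, belong to $X$. Then $Z\in C^{N-1}X\cap C^NY$. With*

$$f_j=f^{(j)}+\sum_{l=1}^j\binom jlA^{(l)}Z^{(j-l)},$$

*we have, uniformly in $\mathbf U$,*

$$\|Z^{(j)}(t)\|_Y\le C\Big(\|Z^{(j)}(t')\|_Y+\sup_{[t',t]}\|f_j\|_Y\Big),\qquad j\le N, \tag{4.4}$$

$$\|Z^{(j)}(t)\|_X\le C\big(\|Z^{(j+1)}(t)\|_Y+\|f_j(t)\|_Y\big),\qquad j<N. \tag{4.5}$$

*For $j=0$,* (4.4) *holds for every solution in $C^0X\cap C^1Y$ with continuous source.*

*Proof.* For a fixed $\lambda_0>0$, the operator $A(t)-\lambda_0$ is dissipative for the scalar product $E_{\mathbf U(t)}$. Both $A(t)$ and $\lambda_0+1-A(t)$ are isomorphisms $X\to Y$, by perturbation from $A_0$. The Lumer–Phillips theorem shows that $A(t)$ is a generator, and that its resolvent has norm at most $(\lambda-\lambda_0)^{-1}$ for $E_{\mathbf U(t)}$.

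The ratio of the norms at times $t$ and $t'$ is at most $e^{C|t-t'|}$, so the family is stable. Kato's theorem gives $Z\in C^0X\cap C^1Y$ and (4.4) for $j=0$.

We apply Duhamel's formula to the difference quotients of $Z$ and pass to the limit. This shows that $Z'$ is the mild solution of (4.3) with source $f_1$.

Suppose now that $1\le j<N$, that $Z\in C^{j-1}X\cap C^jY$, and that $Z^{(j)}$ is the mild solution with source $f_j$. Then $f_{j-1}$ and $f_j-jA'Z^{(j-1)}$ belong to $C^1Y$, and

$$Z^{(j-1)}=A^{-1}\big(Z^{(j)}-f_{j-1}\big).$$

Hence $Z^{(j)}$ is a mild solution for the stable $C^1$ family $A+jA'A^{-1}$, with a source in $C^1Y$ and initial value in $X$. By Kato's theorem and uniqueness of mild solutions, $Z^{(j)}\in C^0X\cap C^1Y$. Then $f_j\in C^1Y$, and difference quotients complete the induction.

Estimate (4.4) follows from Duhamel's formula, and (4.5) from the invertibility of $A(t)$. ∎

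*Proof of Proposition 4.1.* By the implicit function theorem, $F(U,p)=W$ is solved near $0$ by $U=\Gamma(W,p)$. The map $\Gamma$ is analytic from $Y\times\mathbb R^3$ to $X$ and from $Y_1\times\mathbb R^3$ to $X_1$, and $\Gamma(0)=0$.

Put $N=J+1$ and $R=[U_0,a]_{J+2}+\|v\|_{C^{J+4}}$. Let $\mathcal B$ be the set of $U\in C^NX\cap C^0X_1$ such that

$$U^{(j)}(0)=U_j\ \ (j\le N),\qquad \|U\|_{C^0X_1}+\|U\|_{C^1X}\le C_1\delta,\qquad \|U\|_{C^NX}\le C_2R .$$

It contains the Taylor polynomial if $C_1,C_2$ are large. For $U\in\mathcal B$, we solve

$$W'=DF(\mathbf U)(W,p'),\qquad W(0)=U_1, \tag{4.6}$$

and set $\widetilde U=\Gamma(W,p)$. Below, $C$ does not depend on $C_1,C_2$, provided $\delta_1$ is small in terms of them.

**1) The map $U\mapsto\widetilde U$ preserves $\mathcal B$.** Since $p$ is constant near $0$, the formal derivatives $W^{(j)}(0)$ obey the recursion satisfied by $U_{j+1}$. Thus $W^{(j)}(0)=U_{j+1}$ for $j\le N$, and Lemma 4.2 applies. Moreover, $W$ and $F(\mathbf U)$ have the same derivatives at $0$ up to order $N$, and hence so do $\widetilde U$ and $U$.

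The sources in Lemma 4.2 are

$$f_j=D_pF(\mathbf U)\,p^{(j+1)}+\sum_{l=1}^j\binom jl\,\partial_t^l[DF(\mathbf U)]\;\partial_t^{j-l}(W,p').$$

Write $|W|_j=\|W\|_{C^jY}+\|W\|_{C^{j-1}X}$. From (4.4) and (4.5),

$$|W|_1\le C\delta+C\|\mathbf U\|_{C^1X}|W|_1,$$

so $|W|_1\le C\delta$. Applying (2.5) to $\partial_t[DF(\mathbf U)]$ and $(W,p')$, with total order $N-1$, we also get

$$|W|_N\le CR+C\|\mathbf U\|_{C^1X}|W|_N+C\delta\|\mathbf U\|_{C^NX}.$$

The middle term is absorbed on the left. Using $X\subset Y_1$ and (2.5) for $\Gamma$, we obtain

$$\|\widetilde U\|_{C^0X_1}+\|\widetilde U\|_{C^1X}\le C\delta,\qquad \|\widetilde U\|_{C^NX}\le C(1+\delta C_2)R .$$

We choose $C_1,C_2\ge2C$, and then $\delta_1$ small.

**2) Contraction.** For $U,U^*\in\mathcal B$, the difference $W-W^*$ solves (4.3) with zero initial value and source $[DF(\mathbf U)-DF(\mathbf U^*)](W^*,p')$. Its norm in $Y$ is at most $C\delta\|U-U^*\|_X$. Hence, for every $t$,

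$$\sup_{[0,t]}\|\widetilde U-\widetilde U^*\|_X\le C\sup_{[0,t]}\|W-W^*\|_Y\le C\delta\sup_{[0,t]}\|U-U^*\|_X. \tag{4.7}$$

**3) Conclusion.** The iterates converge in $C^0X$ and are bounded in $C^NX$. They therefore converge in $C^JX$ to some $U$ satisfying (4.1). The corresponding functions $W$ converge in $C^JY$, and by (4.6) also in $C^0X$.

In the limit, $W=F(\mathbf U)$ and (4.6) holds. The chain rule gives $A(\mathbf U)(U'-W)=0$, so $U'=F(\mathbf U)$. Also, $U=\Gamma(U',p)\in C^0X_1$.

Conversely, the derivative of a small solution satisfies (4.6). Thus (4.7) gives uniqueness of small solutions on each $[0,t]$, and hence the stated dependence on $v$.

Finally, we have $\|U\|_X\le C(\|W\|_Y+|p|)$ and $\|W\|_Y\le C(\|U\|_X+|p|)$. Estimate (4.2) follows by applying (4.4) to (4.6) with $j=0$. ∎

## 5. Abstract exact controllability result

### 5.1. Control of the low frequencies

Let $\Pi_\Lambda$ be the orthogonal projector onto the span of the $e_j$ with $|\nu_j|\le\Lambda$.

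**Lemma 5.1.** *There are $\mu\in\mathbb N$ and $\theta>0$ with the following property. For $Z\in Y$, $\Lambda\ge1$ and $0<\tau\le1$, there is a real $v\in C_c^\infty(0,\tau)$ such that*

$$e^{\tau A_0}Z+\int_0^\tau e^{(\tau-t)A_0}\mathbf b\,v^{(r)}(t)\,dt=e^{\tau A_0}(1-\Pi_\Lambda)Z,$$

$$\|v\|_{C^l}\le C_l\,e^{C_l\tau^{-\theta}}\Lambda^{\mu+l}\|Z\|_Y,\qquad l\ge0 .$$

*Proof.* See Appendix B. ∎

It is essential that the loss $\mu$ does not depend on $l$.

### 5.2. Proof of Theorem 3.2

We may assume $T\le1$. We set

$$\sigma=4\mu+k+24,\qquad J=6\sigma,\qquad N=J+2,$$

$$t_0=\frac T4,\qquad t_{n+1}=t_n+\frac{T}{4(n+1)^2},\qquad \Lambda_n=\Lambda_0^{(3/2)^n},\qquad \rho_n=\Lambda_n^{\mu+5-\sigma}.$$

The times $t_n$ increase to some $t_\infty<T$. We will choose $\Lambda_0$ large and then $\varepsilon$ small. The constants $C$ below do not depend on $n$, $\Lambda_0$ or $\varepsilon$.

**1) The iteration.** Let $v^0=a\chi$, where $\chi$ is smooth, equal to $1$ near $0$ and supported in $[0,t_0)$. Suppose that $v^n$ has been constructed, with support in $[0,t_n)$. Let $U^n$ be the corresponding solution on $[0,2]$ starting from $U_0$. The induction hypothesis is

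$$\|U^n(t_n)\|_X\le\Lambda_n^{-\sigma}. \tag{5.1}$$

For $n=0$, it follows from (4.1) when $\varepsilon$ is small.

We apply Lemma 5.1 on $(t_n,t_{n+1})$ with $Z=U^n(t_n)$ and $\Lambda=\Lambda_n$. We call the resulting control $v_n$, and set $v^{n+1}=v^n+v_n$.

The logarithm of the factor $C_le^{C_l\tau^{-\theta}}$ grows polynomially in $n$, while $\log\Lambda_n$ grows exponentially. For large $\Lambda_0$ we therefore have

$$\|v_n\|_{C^l}\le\Lambda_n^{\mu+1+l-\sigma},\qquad l\le J+4. \tag{5.2}$$

In particular, $\|v_n\|_{C^k}\le\Lambda_n^{-1}$. The corrections have disjoint supports, so $v^{n+1}$ is small in $C^4$ and Proposition 4.1 applies. It gives $U^{n+1}=U^n$ on $[0,t_n]$.

The sequence $\Lambda_n^J\rho_n$ is increasing and larger than $1$. Thus (4.1) and (5.2) yield

$$\|U^{n+1}\|_{C^JX}\le C\Lambda_n^J\rho_n,\qquad \|U^n\|_{C^JX}\le C\Lambda_n^{2J/3}=C\Lambda_n^{J-2\sigma}. \tag{5.3}$$

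The second bound follows from the first at the preceding step, or directly from (4.1) if $n=0$.

**2) The high frequencies of $U^n(t_n)$ are quadratically small.** Let $Q(\mathbf U)=F(\mathbf U)-DF(0)\mathbf U$. On $I_n=[t_n,2]$ the control $v^n$ vanishes. By (4.2) and (5.1), $\|U^n\|_{C^0(I_n;X)}\le C\Lambda_n^{-\sigma}$. Then (2.4) and (5.3) give

$$\Lambda_n^{-j}\|U^n\|_{C^j(I_n;X)}\le C\Lambda_n^{-\sigma},\qquad j\le J .$$

Since $Q$ and $DQ$ vanish at $0$, the chain rule gives

$$\Lambda_n^{-j}\|\partial_t^jQ(U^n,0)\|_Y\le C\Lambda_n^{-2\sigma}\quad\text{on } I_n,\qquad j\le J .$$

Iterating the identity $U^n=A_0^{-1}\big(\partial_tU^n-Q(U^n,0)\big)$, we find on $I_n$

$$U^n=A_0^{-J}\partial_t^JU^n-\sum_{j<J}A_0^{-j-1}\partial_t^jQ(U^n,0).$$

On the range of $1-\Pi_{\Lambda_n}$, the operator $A_0^{-1}$ has norm at most $\Lambda_n^{-1}$. With (5.3), we conclude that

$$\|(1-\Pi_{\Lambda_n})U^n(t_n)\|_X\le C\Lambda_n^{-2\sigma}. \tag{5.4}$$

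**3) The new error.** On $I_n$, estimates (4.2), (5.1) and (5.2) give $\|\mathbf U^{n+1}\|_{C^0X}\le C\rho_n$. By (2.4), (5.2) and (5.3),

$$\|\mathbf U^{n+1}\|_{C^1(I_n;X)}\le C\Lambda_n\rho_n. \tag{5.5}$$

Hence $\|Q(\mathbf U^{n+1})\|_{C^1(I_n;Y)}\le C\Lambda_n\rho_n^2$. Duhamel's formula and the choice of $v_n$ give

$$U^{n+1}(t_{n+1})=e^{(t_{n+1}-t_n)A_0}(1-\Pi_{\Lambda_n})U^n(t_n)+\int_{t_n}^{t_{n+1}}e^{(t_{n+1}-t)A_0}Q(\mathbf U^{n+1})\,dt .$$

Applying $A_0$ and integrating by parts bounds the $X$-norm of the integral by $C\|Q(\mathbf U^{n+1})\|_{C^1(I_n;Y)}$. Together with (5.4), this yields

$$\|U^{n+1}(t_{n+1})\|_X\le C\Lambda_n^{2\mu+11-2\sigma}\le C\Lambda_n^{-1}\Lambda_n^{-3\sigma/2}\le\Lambda_{n+1}^{-\sigma}$$

for large $\Lambda_0$. This is (5.1) at rank $n+1$.

**4) Conclusion.** The series $v=v^0+\sum_nv_n$ converges in $C^k$, and $v=0$ on $[t_\infty,T]$. Define $U=U^n$ on $[0,t_n]$ and $U=0$ on $[t_\infty,T]$.

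By (5.5), $U$ and $U'$ tend to $0$ in $X$ as $t\uparrow t_\infty$. Then $U=\Gamma(U',p)$ tends to $0$ in $X_1$. So $U\in C^0X_1\cap C^1X$ solves (3.1) on $[0,T]$ and vanishes near $T$. ∎

## Appendix A. The Dirichlet–Neumann operator

*Proof of Lemma 2.1.* **1)** Let $\Sigma=\mathbb T\times(0,S_0)$. Let $\vartheta\in H^{r+1/2}(\Sigma)$ be harmonic, equal to $S-S_0$ on the top and to $0$ on the bottom. The change of variable $y=z+\vartheta(x,z)$ turns Laplace's equation into

$$\operatorname{div}\big((1+M)\nabla\varphi\big)=0,\qquad 1+M=\begin{pmatrix}1+\vartheta_z&-\vartheta_x\\-\vartheta_x&\dfrac{1+\vartheta_x^2}{1+\vartheta_z}\end{pmatrix}.$$

Since $r-\frac12>1$, the space $H^{r-1/2}(\Sigma)$ is an algebra and acts by multiplication on $H^{\sigma-1/2}(\Sigma)$. The matrix $M$ is analytic in $S$ with values in this algebra, and vanishes at $S_0$.

Let $\mathcal P$ be the orthogonal projector of $L^2(\Sigma)^2$ onto the gradients of $H^1$ functions vanishing on the top. By elliptic regularity in the flat strip and interpolation, it is bounded on every $H^\rho(\Sigma)^2$ with $\rho\ge0$. If $\varphi_0$ is the solution for $M=0$, the weak formulation reads

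$$\nabla\varphi=\nabla\varphi_0-\mathcal P(M\nabla\varphi).$$

A Neumann series shows that $\psi\mapsto\nabla\varphi$ is analytic in $S$ as an operator $H^\sigma\to H^{\sigma-1/2}(\Sigma)^2$.

For $\sigma=r$, the function $G(S)\psi$ is the trace on the top of the second component of $(1+M)\nabla\varphi$. For $\sigma=\frac12$, we use $\int\tilde\psi\,G(S)\psi=\int_\Sigma(1+M)\nabla\varphi\cdot\nabla\tilde\varphi$. The intermediate cases follow by interpolating the terms of the power series.

**2)** Assume first that all functions are smooth, and return to the variables $(x,y)$. The variation of $\varphi$ is harmonic, satisfies the bottom condition, and has trace $-B\dot S$. The variation of $(\varphi_y-S_x\varphi_x)|_{y=S}$ is thus

$$-G(S)(B\dot S)+\dot S(\varphi_{yy}-S_x\varphi_{xy})-\dot S_xV .$$

Since $\varphi_{yy}-S_x\varphi_{xy}=-V_x$ on the surface, this is the stated formula. By the first point, both sides are continuous in $(S,\psi,\dot S)\in H^3\times H^3\times H^2$ with values in $H^1$. The formula extends by density.

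**3)** Let $\varphi$ be the harmonic extension of $w$. The field $\mathbf f=(f,\ fS_x\,y/S)$ is tangent to the top and to the bottom, and its Lipschitz norm is at most $C\|f\|_{H^2}$. On the top, $\mathbf f\cdot\nabla\varphi=fw_x$.

We integrate the divergence of $(\mathbf f\cdot\nabla\varphi)\nabla\varphi-\frac12|\nabla\varphi|^2\mathbf f$ over the fluid domain. This gives Rellich's identity

$$\int fw_x\,G(S)w\,dx=\iint\Big(\nabla\varphi\cdot D\mathbf f\,\nabla\varphi-\tfrac12|\nabla\varphi|^2\operatorname{div}\mathbf f\Big).$$

The claim follows from $\iint|\nabla\varphi|^2=\int w\,G(S)w\le C\|w\|_{H^{1/2}}^2$. ∎

## Appendix B. Moment problem

We need the dependence of the solution on the length of the time interval. We therefore carry out the cluster argument of [9] with the product and multiplier construction of [10, 21].

*Proof of Lemma 5.1.* For $j\in\mathbb Z^*$, let

$$P_j(z)=\prod_{l\ne j}\Big(1-\frac z{\nu_l-\nu_j}\Big).$$

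The factors with $|\nu_l-\nu_j|<1$ form the cluster of $\nu_j$. Their number is at most a fixed integer $\mathcal M$, and each is bounded by $C(1+|\nu_j|)^d(1+|z|)$. For the remaining factors, Assumptions I.1 give

$$\sum_{|\nu_l-\nu_j|\ge1}\log\Big(1+\frac{|z|}{|\nu_l-\nu_j|}\Big)\le C\int_1^\infty\frac{|z|\,R^\alpha}{R(R+|z|)}\,dR\le C|z|^\alpha .$$

Hence $P_j$ is entire and $|P_j(z)|\le C(1+|\nu_j|)^{d\mathcal M}e^{C|z|^\alpha}$.

We use the convention $\hat f(z)=\int e^{-izt}f(t)\,dt$. Fix $\beta\in(\alpha,1)$ and a Gevrey function $\chi_0$ supported in $[\frac14,\frac34]$, with $\hat\chi_0(0)=1$ and $|\hat\chi_0(\xi)|\le Ce^{-|\xi|^\beta}$ on $\mathbb R$. Define $u_j$ by

$$\hat u_j(z)=P_j(z-\nu_j)\,\hat\chi_0\big(\tau(z-\nu_j)\big).$$

This function decreases rapidly on $\mathbb R$, and $P_j$ has order less than $1$. By the Paley–Wiener theorem, $u_j$ is smooth and supported in $[\tau/4,3\tau/4]$. By construction, $\hat u_j(\nu_l)=\delta_{jl}$.

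With $\theta=\alpha\beta/(\beta-\alpha)$, Fourier inversion gives

$$\|u_j\|_{C^l}\le C_l(1+|\nu_j|)^{d\mathcal M+l}\int_{\mathbb R}(1+|\xi|)^le^{C|\xi|^\alpha-|\tau\xi|^\beta}d\xi\le C_l(1+|\nu_j|)^{d\mathcal M+l}e^{C_l\tau^{-\theta}}.$$

Let $z_j$ and $b_j$ be the coordinates of $Z$ and $\mathbf b$ in the basis $(e_j)$. The required identity is equivalent to $\hat v(\nu_j)=c_j$ for all $j$, where

$$c_j=-\frac{z_j}{(i\nu_j)^r\,b_j}\quad\text{if }|\nu_j|\le\Lambda,\qquad c_j=0\quad\text{otherwise}.$$

Since $c_{-j}=\bar c_j$, the real function $v=\operatorname{Re}\sum_jc_ju_j$ solves this problem. The sum has at most $C\Lambda$ terms, and $|c_j|\le C\Lambda^d\|Z\|_Y$. The estimate follows with $\mu=d\mathcal M+d+1$. ∎
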